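\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

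\begin{document}

\title[Manifolds without Alexandrov metrics]{Dirac operators and piecewise-linear manifolds without Alexandrov metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a self-adjoint Dirac operator on every closed spin topological manifold with an Alexandrov metric or, more generally, a non-collapsed $\RCD$ metric. This operator satisfies the Lichnerowicz inequality and orients the manifold in real $K$-theory. It follows that in every dimension $n\geq 13$ there are closed piecewise-linear manifolds that admit no Alexandrov metric, even up to homotopy equivalence.
\end{abstract}

\maketitle

\section{Main Results}

An \emph{Alexandrov metric} on a closed topological manifold is a length metric that induces the given topology and has curvature bounded below in the sense of triangle comparison \cite{BGP}. Every closed smooth manifold has one. Galaz-Garc\'ia and Zarei \cite[Corollary~B]{GZ} proved that the same holds for closed topological manifolds of cohomogeneity one, and recorded the question of whether it holds for all topological manifolds (see also \cite{AT,Ka}). The lack of a smooth structure is not in itself an obstruction: Ge and Qian \cite{GQ} have found Alexandrov metrics on manifolds that are not even piecewise-linear. In this article we show that the answer is negative, already for piecewise-linear manifolds. The obstruction is a homotopy invariant and comes from the Dirac operator.

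Only a lower bound on the Ricci curvature is needed. By an \emph{$\RCD(K,n)$ manifold} we mean a closed, connected topological $n$-manifold $X$ with a compatible metric $d$ such that $(X,d,\mathcal H^n)$ is an $\RCD(K,n)$ space, that is, a non-collapsed space in the sense of \cite{DG}. An Alexandrov metric of curvature at least $\kappa$ has this property with $K=(n-1)\kappa$ (see \cite{Pe,ZZ}). We call $X$ \emph{spin} if $w_1(X)=w_2(X)=0$. Our first result concerns the Dirac operator of such a space, which is defined, together with its test spinors, in Section~\ref{S:SETUP}.

\begin{theorem}\label{T:DIRAC}
Let $X$ be a spin $\RCD(K,n)$ manifold, $n\geq 3$. Then the Dirac operator of $X$ is essentially self-adjoint on test spinors. Its closure $D$ has compact resolvent, has bounded commutators with Lipschitz functions, and satisfies
\begin{equation}\label{E:LICH}
\int_X|D\phi|^2\ \geq\ \int_X|\nabla\phi|^2+\frac{nK}{4}\int_X|\phi|^2
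\end{equation}
on its domain. In particular, if $K>0$, every $L^2$ harmonic spinor vanishes.
\end{theorem}

For smooth metrics this is the classical theorem of Lichnerowicz (see \cite{LM}). The closest singular results we know of concern cones and edges (Chou \cite{Ch}, Albin and Gell-Redman \cite{AG}) and continuous metrics of class $W^{1,n}$ on smooth manifolds (Lee and LeFloch \cite{LL}). On Lipschitz manifolds one has Teleman's signature operator \cite{Te}. In Theorem~\ref{T:DIRAC} there is no smooth structure, and the singular points may be dense.

A closed, connected, oriented $n$-manifold $X$ is \emph{$KO$-orientable} if a degree one map $X\to S^n$ induces a surjection $KO_n(X)\to\widetilde{KO}_n(S^n)\cong\Z$. This depends only on the homotopy type of $X$. Smooth spin manifolds are $KO$-orientable by work of Atiyah, Bott and Shapiro \cite{ABS}. For topological manifolds, Sullivan's orientation (see \cite{MM}) is available only after inverting $2$. Our second theorem says that a lower curvature bound restores the integral statement.

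\begin{theorem}\label{T:KO}
Every spin $\RCD(K,n)$ manifold is $KO$-orientable. In particular, so is every closed spin topological manifold with an Alexandrov metric.
\end{theorem}

This condition can fail for piecewise-linear manifolds, and we obtain our third theorem.

\begin{theorem}\label{T:PL}
For every $n\geq 13$ there is a closed, $2$-connected piecewise-linear $n$-manifold $M$ such that no closed topological manifold homotopy equivalent to $M$ admits an Alexandrov metric, or any metric making it an $\RCD(K,n)$ manifold for some $K\in\R$.
\end{theorem}

The manifold $M$ is an $S^{n-10}$ block bundle over $S^{10}$. The guiding picture is that its failure to be smooth is measured by one of Hitchin's exotic $9$-spheres, which have no metric of positive scalar curvature \cite{Hi}. We do not claim that $13$ is the least possible dimension. Together with \cite{BGP} and \cite[Corollary~B]{GZ}, Theorem~\ref{T:PL} gives:

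\begin{corollary}
Let $X$ be a closed manifold homotopy equivalent to one of the manifolds in Theorem~\ref{T:PL}. Then $X$ is not homeomorphic to a Gromov--Hausdorff limit, collapsed or not, of closed Riemannian manifolds of a fixed dimension with a uniform lower sectional curvature bound. Moreover, $X$ admits no topological action of cohomogeneity one.
\end{corollary}

The main point in Theorem~\ref{T:DIRAC} is self-adjointness. It fails on a flat cone of angle slightly larger than $2\pi$, so it cannot follow from closeness to $\R^n$ alone. On almost Euclidean balls we use the sign of the curvature to bound solutions of the Dirac equation by a positive power of the Jacobian of a harmonic chart (Proposition~\ref{P:DECAY}). Here we borrow the renormalization of harmonic coordinates from Cheeger and Naber \cite{CN}, and averages over level sets of the Green function from Colding and Minicozzi \cite{CM}. The remaining points are treated by blowing up.

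Section~\ref{S:SETUP} contains the construction of the Dirac operator. In Section~\ref{S:TOOLS} we prove \eqref{E:LICH} and collect its consequences, and in Section~\ref{S:REG} we study the Dirac equation in a harmonic chart. Theorems~\ref{T:DIRAC}, \ref{T:KO} and \ref{T:PL} are proved in Sections~\ref{S:DIRAC}, \ref{S:KO} and \ref{S:PL}.

\section{Setup}\label{S:SETUP}

\subsection{Notation}
Throughout, $X$ is an $\RCD(K,n)$ manifold with $n\geq3$. Integrals are taken with respect to $\mathcal H^n$, and $\|f\|_{s,B}$ is the $L^s$ norm for the normalized measure on $B$. We fix exponents
\[
p=\frac{2n}{n+1}<p_1<2<q=\frac{2n}{n-1}<2^*=\frac{2n}{n-2}.
\]
Thus $p$ and $q$ are conjugate, $1/p-1/q=1/n$, and the conjugate $p_1'$ of $p_1$ is less than $q$. We will use the following known facts.

\begin{itemize}
\item[(F1)] If $r_i\to0$, the spaces $(X,d/r_i,x_i)$ subconverge, with their measures, to a non-collapsed $\RCD(0,n)$ space, which we call a \emph{blow-up}. Tangent cones are metric cones, and equal $\R^n$ at almost every point \cite{DG}. No blow-up is a half-space, since the manifold $X$ would otherwise have boundary points, by \cite[Theorem~1.2]{BNS}.

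\item[(F2)] Let $\cA=W^{1,2}\cap L^\infty$ and let $\cV$ be the $\cA$-module of bounded vector fields in Gigli's Sobolev space $H^{1,2}_C(TX)$ \cite{G1}. The tangent module has rank $n$. The covariant derivative on $\cV$ is local and obeys the Leibniz rules, $\<\cV,\cV\>\subset\cA$, and $\dv V=\tr\nabla V$ \cite{Ha}. Lipschitz functions $h$ with $\Delta h\in L^2$ are dense in $W^{1,2}$, satisfy $\nabla h\in\cV$, and have symmetric Hessian. For $V\in\cV$ and harmonic $v$, the Bochner inequality gives
\begin{align}
\int(\dv V)^2-\tr(\nabla V\circ\nabla V)&\geq K\int|V|^2,\label{E:BOCH1}\\
\Delta|\nabla v|^2&\geq2|\nabla^2v|^2+2K|\nabla v|^2.\label{E:BOCH2}
\end{align}

\item[(F3)] On $X$ and its blow-ups we have the Sobolev and Poincar\'e inequalities, the mean value inequality for non-negative subsolutions, interior Lipschitz estimates for functions with bounded Laplacian, and cutoff functions on $r$-balls with $r|\nabla\chi|+r^2|\Delta\chi|\leq C$ (see \cite{BB,Ji,MN}). In particular, the Green function $\Gamma$ of a small ball $2B$ satisfies $C^{-1}d^{2-n}\leq\Gamma\leq Cd^{2-n}$ and $|\nabla\Gamma|\leq Cd^{1-n}$ on $B\times B$. The constants depend only on $n$ and a lower bound for volume ratios.

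\item[(F4)] Along a sequence converging to a blow-up, functions locally bounded in $W^{1,s}$, $s>1$, subconverge in $L^s_\loc$, and limits of $W^{1,2}$-bounded subsolutions are subsolutions. Bounded sequences of harmonic functions subconverge locally uniformly and strongly in $W^{1,2}_\loc$. Every harmonic function on the blow-up is such a limit on each ball \cite{AH1,AH2}.
\end{itemize}

\subsection{Harmonic charts}
The Gram matrix of a harmonic map $u$ to $\R^n$ is $G=(\<\nabla u^i,\nabla u^j\>)$. For a positive definite matrix $G$, let $L(G)$ be the lower triangular matrix with positive diagonal such that $LGL^t=I$. The map $u$ is \emph{$\delta$-splitting} on $B=B_r(x)$ if
\[
\sup_B|\nabla u|\leq C(n),\qquad \|G-I\|_{1,B}\leq\delta,\qquad r\|\nabla^2u\|_{2,B}\leq\delta.
\]
We fix a small $\eps>0$, depending only on $n$, and write $\Psi$ for any constant that depends only on $n$ and $\eps$ and tends to zero with $\eps$.

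Suppose that $|K|r^2\leq\eps$, that $B_r(x)$ has at least $1-\eps$ times the Euclidean volume, and that some linear transform of $u$ is $\eps$-splitting on $B_r(x)$. The transformation theorem (\cite{CN,CJN}; see \cite[Section~3]{BNS} for $\RCD$ spaces) asserts the following for all $y\in B_{r/10}(x)$ and $t\leq r/10$. The average $G_{y,t}$ of $G$ over $B_t(y)$ is positive definite and, with $T_{y,t}=L(G_{y,t})$,
\begin{equation}\label{E:TRANS}
T_{y,t}u\ \text{is $\Psi$-splitting on $B_t(y)$ and distorts distances there by $\leq\Psi t$.}
\end{equation}
In particular, $u$ is injective near $x$.

\begin{defn}
A \emph{chart} is the restriction of a harmonic map $u$ to an open set on which it is injective and which is covered by balls $B_{r/10}(x)$ as above. The \emph{regular set} $\cR$ is the union of the domains of all charts.
\end{defn}

Charts are topological coordinate systems, by invariance of domain. Almost Euclidean balls carry splitting maps, so there is $\eps_0\in(0,1)$ such that $\cR$ contains the center of every small ball with at least $1-\eps_0$ times the Euclidean volume \cite{BNS,DG}. Thus $\cR$ is open and has full measure.

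In a chart, where $\det G>0$, put $L=L(G)$ and
\[
e_i=\sum_lL_{il}\nabla u^l,\qquad A^i_{jk}=\sum_lL_{il}\nabla^2u^l(e_j,e_k),\qquad\Omega=|A|.
\]
The orthonormal frame $(e_i)$ and the function $\Omega$ do not change when $u$ is replaced by $T_{y,t}u$.

\begin{lem}\label{L:OMEGA}
In a chart, $\det G>0$ almost everywhere, and on small balls $B=B_t(y)$ we have $\|\Omega\|_{p_1,B}\leq C\|\nabla^2T_{y,t}u\|_{2,B}\leq\Psi/t$.
\end{lem}

\begin{proof}
By \eqref{E:TRANS}, on every small ball $\log\det G$ is within $\Psi$ of a constant, outside a set of relative measure $\Psi$. The Lebesgue density theorem gives the first assertion. By the John--Str\"omberg theorem (see \cite{ST}), $\log\det G$ has local BMO norm at most $\Psi$. Let $G'$ be the Gram matrix of $T_{y,t}u$. The John--Nirenberg inequality gives $\|1/\det G'\|_{m,B}\leq C$ for any prescribed $m$, once $\eps$ is small. Since $\Omega\leq C(\det G')^{-1/2}|\nabla^2T_{y,t}u|$, H\"older's inequality concludes the proof.
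\end{proof}

Let $P_k=L\,e_k(G)\,L^t$, so that $(P_k)_{ij}=A^i_{jk}+A^j_{ik}$. For a symmetric matrix $P$, let $\hat P$ be the skew matrix for which $\hat P-\frac12P$ is lower triangular. Differentiating $LGL^t=I$ gives $e_k(L)L^{-1}=\hat P_k-\frac12P_k$. Hence the connection coefficients are
\begin{equation}\label{E:CONN}
\omega_{kij}=\<\nabla_ke_i,e_j\>=(\hat P_k)_{ij}+\tfrac12(A^i_{jk}-A^j_{ik}).
\end{equation}
To make this precise, let $\cA_u$ be the ideal of functions in $\cA$ that have compact support in the chart and vanish on $\{\det G<\delta\}$ for some $\delta>0$. For $a\in\cA_u$ we have $ae_i\in\cV$, and $\nabla(ae_i)$ is given by \eqref{E:CONN} and the Leibniz rule. Note that $\Omega$ is square integrable on $\{a\neq0\}$.

We will use the cutoff functions $\zeta_m=\zeta(m+\log\det G)$, where $\zeta$ is smooth and non-decreasing, $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. They satisfy $|\nabla\zeta_m|\leq C\Omega$, and $\zeta_m\to1$, $\nabla\zeta_m\to0$ almost everywhere.

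\subsection{Spinors}
Let $\SG(n)$ be the monoid of degree one self-maps of $S^{n-1}$. The inclusion of $\SO(n)$ is an isomorphism on fundamental groups, so the double cover of $\SG(n)$ contains $\Spin(n)$. Given positively oriented topological coordinates $u,u'$, restrict $u'\circ u^{-1}$ to a small sphere about $u(x)$ and project radially. The resulting maps to $\SG(n)$ are the transition functions of the tangent spherical fibration. They are well defined, and form a cocycle, up to the canonical homotopies obtained by varying the radii. A spin structure amounts to a compatible system of lifts to the double cover.

From now on $X$ has a fixed spin structure. A \emph{spin chart} is a positively oriented chart together with an isomorphism between the spin structure of $X$ and the one pulled back from $\R^n$. Spin charts cover $\cR$, and their transition functions have preferred lifts.

\begin{lem}
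Let $u,u'$ be spin charts and $g=(\<e_i',e_j\>)$. Then $g$ takes values in $\SO(n)$ and has a preferred lift $\tilde g$ to $\Spin(n)$, of class $W^{1,p_1}_\loc$. These lifts form a cocycle.
\end{lem}

\begin{proof}
Letting $m\to\infty$ in $\zeta_m\zeta'_mg$ shows that $g\in W^{1,p_1}_\loc$, with $|\nabla g|\leq C(\Omega+\Omega')$. By Lemma~\ref{L:OMEGA} and the Poincar\'e inequality, $g$ has mean oscillation at most $\Psi$ on small balls $B_r(x)$. Let $g(x,r)$ be the orthogonal matrix nearest to its average. Put $v=T_{x,r}(u-u(x))$ and define $v'$ likewise. By \eqref{E:TRANS}, the gradient of the harmonic map $v'-g(x,r)v$ is small in the mean, so $|v'-g(x,r)v|\leq\Psi r$ on $B_{r/2}(x)$. Since $v$ is open, $v(B_{r/2}(x))$ contains the ball of radius $r/3$. Thus the self-map of $S^{n-1}$ given by $v'\circ v^{-1}$ at radius $r/4$ is uniformly close to $g(x,r)$.

The matrices $T_{x,r}$ lie in a contractible group, so this self-map is canonically homotopic to the transition function. Hence $g(x,r)\in\SO(n)$, and $g(x,r)$ inherits a lift $\tilde g(x,r)$ that is continuous in $(x,r)$ and satisfies the cocycle condition up to an error $\Psi$. At Lebesgue points of $g$, the lifts converge as $r\to0$ to a lift $\tilde g(x)$. The limits form a cocycle up to sign, and the sign is $+1$ because the error is small.

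The function $g(x,r)$ varies by at most $\Psi$ when $x$ moves by $r$ and $r$ changes by a factor of two. On this scale the increments of $\tilde g(x,r)$ are therefore comparable to those of $g(x,r)$. Telescoping the Poincar\'e inequality gives $|\tilde g(x)-\tilde g(y)|\leq Cd(x,y)(M|\nabla g|(x)+M|\nabla g|(y))$ for nearby Lebesgue points, where $M$ is the local maximal operator. Thus $\tilde g\in W^{1,p_1}_\loc$.
\end{proof}

Fix an irreducible real Clifford module $\bS$, with skew generators $c_i$ satisfying $c_ic_j+c_jc_i=-2\delta_{ij}$.

\begin{defn}
A \emph{spinor} $\phi$ is given in each spin chart by a measurable function $f$ with values in $\bS$, subject to $f'=\tilde gf$. Clifford multiplication, the connection and the \emph{Dirac operator} are given by
\[
e_i\cdot f=c_if,\qquad\nabla_kf=e_k(f)+\tfrac14\sum_{i,j}\omega_{kij}c_ic_jf,\qquad D=\sum_kc_k\nabla_k.
\]
A \emph{$u$-test spinor} is one supported in the chart $u$, with components in $\cA_u$. A \emph{test spinor} is a finite sum of these.
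\end{defn}

By the chain rule these operations are independent of the chart, and they obey the usual pointwise Leibniz rules. Test spinors are dense in $L^2$. The operator $D$ is symmetric on them, because $\<D\phi,\phi'\>-\<\phi,D\phi'\>$ is the divergence of $\sum\<c_i\phi,\phi'\>e_i\in\cV$.

The matrices $A^i$ are symmetric and trace free. Hence $\sum A^j_{ik}c_kc_ic_j=0$ and $\sum A^i_{jk}c_kc_ic_j=-\sum_k(\tr P_k)c_k$. So \eqref{E:CONN} gives
\begin{equation}\label{E:D}
Df=\sum_kc_k\big(e_k(f)-\Lambda(P_k)f\big),\qquad\Lambda(P)=\tfrac18\tr P-\tfrac14\sum_{i,j}\hat P_{ij}c_ic_j.
\end{equation}
Note that $\Lambda$ is linear and $\<\Lambda(P)\sigma,\sigma\>=\frac18(\tr P)|\sigma|^2$.

\section{Tools and further definitions}\label{S:TOOLS}

We first prove the Lichnerowicz inequality. The curvature tensor enters as a distribution, as in \cite{G2}.

\begin{prop}
Inequality \eqref{E:LICH} holds for test spinors.
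\end{prop}

\begin{proof}
Let $\phi=\sum\phi_\alpha$, where $\phi_\alpha$ is a $u_\alpha$-test spinor. Choose $a_\alpha\in\cA_{u_\alpha}$ equal to $1$ where $\phi_\alpha\neq0$, and put $\chi_\alpha=a_\alpha/\max(1,\sum a_\beta^2)^{1/2}$. Then $\chi_\alpha\phi$ is a $u_\alpha$-test spinor, and $\sum\chi_\alpha^2=1$ where $\phi\neq0$. Hence
\[
\sum_\alpha\big(|D(\chi_\alpha\phi)|^2-|\nabla(\chi_\alpha\phi)|^2\big)=|D\phi|^2-|\nabla\phi|^2,
\]
and we may work in a single chart.

Let $s$ be a function, vector field or spinor with components in $\cA$. Let $\beta$ be a $2$-form with values of the same kind and components in $\cA_u$. Put
\[
\cN(\beta,s)=\int\sum_{i,j}\<(\nabla_i\beta)^{ij},\nabla_js\>.
\]
In the scalar case $\cN=0$. Indeed, if $\nabla s\in\cV$, the integrand is the divergence of $\sum\beta^{ij}e_j(s)e_i$, and such $s$ are dense. In all cases, for $h\in\cA$,
\begin{equation}\label{E:TENS}
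\cN(\beta,hs)-\cN(h\beta,s)=\cN(\<\beta,s\>,h)=0.
\end{equation}
If $b$ is a scalar $2$-form and $\sigma,\tau$ have constant components, then $\cN(b\otimes\tau,\sigma)=\<\tau,R(b)\sigma\>$, where
\[
R(b)=\int\sum_{i,j}\Big((\nabla_ib)^{ij}\omega_j-\tfrac12b^{ij}[\omega_i,\omega_j]\Big)\in\mathfrak{so}(n)
\]
acts in the vector or the spin representation, and $\omega_j$ is the connection matrix.

For $h\in\cA_u$, define real numbers $R_{ijkl}(h)=\<R(h\,e_i\wedge e_j)e_k,e_l\>$. They are skew in $i,j$ and in $k,l$. If $\beta$ is a $3$-form, regarded as a vector valued $2$-form, then $\cN(\beta,\nabla u^m)=0$ by symmetry of the Hessian. By \eqref{E:TENS}, $\cN(\beta,e_k)=0$, which is the first Bianchi identity. Thus $R_{ijkl}(h)$ is an algebraic curvature tensor, and consequently
\[
\sum R_{ijkl}(h)c_ic_jc_kc_l=-2\sum R_{ijij}(h).
\]

For $V=ve_k$ with $v\in\cA_u$, and $\beta^{ij}=V^ie_j-V^je_i$, the left side of \eqref{E:BOCH1} is $\cN(\beta,V)=\sum_jR_{kjkj}(v^2)$. Summing over $k$ gives $\sum R_{ijij}(v^2)\geq nK\int v^2$.

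Finally, write $\phi=\sum f_a\sigma_a$ in an orthonormal basis of $\bS$, and take $\beta^{ij}=c_ic_j\phi$ for $i\neq j$. Then
\begin{align*}
\int|D\phi|^2-|\nabla\phi|^2=\cN(\beta,\phi)&=\tfrac18\sum R_{ijkl}(f_af_b)\<c_ic_j\sigma_a,c_kc_l\sigma_b\>\\
&=\tfrac14\sum R_{ijij}(f_a^2)\geq\frac{nK}4\int|\phi|^2.\qedhere
\end{align*}
\end{proof}

From now on $D$ is the closure of the Dirac operator, and $\cD$ is its domain. By the proposition, $\nabla$ extends to $\cD$ and \eqref{E:LICH} holds there. Lipschitz functions $\chi$ preserve $\cD$, and $[D,\chi]=\nabla\chi\cdot{}$. We write $\psi\in\cD_\loc(U)$ if $\chi\psi\in\cD$ for all Lipschitz $\chi$ with compact support in $U$.

For $\phi\in\cD$ we have $|\phi|\in W^{1,2}(X)\subset L^{2^*}$, since $|\nabla|\phi||\leq|\nabla\phi|$ for test spinors. In a chart, $|\nabla f|\leq|\nabla\phi|+C\Omega|\phi|$. Hence the graph norm of $\phi$ controls
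\begin{equation}\label{E:SOB}
\|\phi\|_{L^{2^*}}\quad\text{and, locally,}\quad\|f\|_{W^{1,s_0}},\qquad\text{where }1/s_0=1/p_1+1/2^*<1.
\end{equation}
A bounded sequence in $\cD$ thus has a subsequence that converges almost everywhere and is bounded in $L^{2^*}$. So \emph{the inclusion $\cD\subset L^2$ is compact}. The same argument applies along blow-ups.

\begin{lem}\label{L:LIMIT}
Let $X_i=(X,d/r_i,x_i)$ converge to a blow-up $Y$, and let $V\subset Y$ be an open set that is a flat Riemannian manifold. Let $u_i$ be harmonic maps converging to a coordinate system $u$ on $V$. Then, over each relatively compact subset of $V$, $u_i$ is eventually a chart.

Suppose that these are spin charts, and that $\phi_i\in\cD_\loc$, with $\phi_i$ and $\nabla\phi_i$ locally bounded in $L^2$. Then, along a subsequence, the components of $\phi_i$ converge in $L^2_\loc(V)$ to the components, in the frame of $u$, of a spinor $\phi$, and $D\phi_i\to D\phi$ weakly.
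\end{lem}

\begin{proof}
By (F4), the Gram matrices converge in every $L^m_\loc$, $m<\infty$. Together with \eqref{E:BOCH2}, this shows that linear transforms of $u_i$ are $\eps$-splitting on balls of a fixed small radius. So $u_i$ is injective on balls of a fixed radius. Since it is uniformly close to the injective map $u$, it is a chart.

By \eqref{E:SOB} and (F4), the components $f_i$ subconverge in $L^q_\loc$. For a smooth, compactly supported function $h$ on $u(V)$,
\[
\int h(u_i)\<\nabla u_i^l,\nabla f_i\>=-\int f_i\sum_m\<\nabla u_i^l,\nabla u_i^m\>(\partial_mh)(u_i).
\]
Since $\nabla u^l=\sum(L^{-1})_{lk}e_k$ and the bounded matrices $L^{-1}$ converge strongly, this identifies the weak $L^{s_0}$ limit of $e_k(f_i)$ as $e_k(f)$. The same argument, applied to the Gram matrices, shows that the $P_k$ converge weakly in $L^{p_1}_\loc$ to those of $u$. As $p_1'<q$, we can pass to the limit in \eqref{E:D}.
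\end{proof}

\begin{lem}\label{L:SUB}
Let $\lambda\in\R$ and $C_\lambda=C(n)(\lambda^2+|K|)$.
\begin{itemize}
\item[(1)] If $D^*D\psi=\lambda^2\psi$, then $\psi$ is bounded, and there is a constant $C$ such that $\int_{B_r(x)}|D\psi|^2\leq Cr^{n-2}$ for all balls.
\item[(2)] If $\psi\in\cD_\loc(U)$ and $D\psi=\lambda\psi$, then $v=|\psi|^{1-1/n}$ lies in $W^{1,2}_\loc(U)$ and $\Delta v\geq-C_\lambda v$. For Lipschitz $\chi$ with compact support in $U$,
\[
\int|\nabla(\chi\psi)|^2\leq\int(|\nabla\chi|^2+C_\lambda\chi^2)|\psi|^2.
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $w=|\psi|^2+\delta$ and $h=\chi w^{(\gamma-2)/4}$, where $0<\gamma\leq2$. By the chain rule, $h\psi$ and $h^2\psi$ lie in $\cD$. In both cases,
\begin{equation}\label{E:IMS}
\int|D(h\psi)|^2=\int\<D\psi,D(h^2\psi)\>+|\nabla h|^2|\psi|^2=\int(\lambda^2h^2+|\nabla h|^2)|\psi|^2.
\end{equation}
With $\gamma=2$, this and \eqref{E:LICH} give the last assertion of (2). For general $\gamma$ they give
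\[
\frac1\gamma\int\<\nabla\chi^2,\nabla w^{\gamma/2}\>+\int h^2\big(|\nabla\psi|^2-(2-\gamma)|\nabla|\psi||^2\big)\leq C_\lambda\int\chi^2w^{\gamma/2}.
\]
In (1) take $\gamma=1$. Then $w^{1/2}$ is a subsolution, hence bounded, and the energy bound follows from \eqref{E:IMS}.

In (2) take $\gamma=1-1/n$ and use the refined Kato inequality (cf.~\cite{CGH}). Namely, in an orthonormal basis whose first vector is parallel to $\nabla|\psi|$,
\[
|\nabla\psi|^2\geq|\nabla_1\psi|^2+\tfrac1{n-1}|D\psi-c_1\nabla_1\psi|^2\geq\big(1+\tfrac1n\big)|\nabla|\psi||^2-\lambda^2|\psi|^2.
\]
Hence $\Delta w^{\gamma/2}\geq-C_\lambda w^{\gamma/2}$. Now let $\delta\to0$, using Caccioppoli's inequality.
\end{proof}

\section{The Dirac equation on the regular set}\label{S:REG}

The goal of this section is the following regularity result.

\begin{prop}\label{P:REG}
If $\psi\in L^2$ and $D^*\psi=\lambda\psi$ with $\lambda\in\R$, then $\psi\in\cD_\loc(\cR)$.
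\end{prop}

Fix a spin chart $u$ and a point $x_0$ in it. We rescale the metric so that $|K|\leq\eps$ and $|\lambda|\leq1$, and so that \eqref{E:TRANS} and Lemma~\ref{L:OMEGA} hold on all balls of radius at most $100$ centered in $B_{100}(x_0)$. Write $B=B_2(x_0)$. We say that $\psi\in L^q(B)$ solves $D\psi=\eta\in L^1(B)$ \emph{weakly} if $\int\<\psi,D\phi\>=\int\<\eta,\phi\>$ for all $u$-test spinors $\phi$ supported in $B$. We identify spinors with their components.

\subsection{Reduction to a scalar equation}
Let $\psi$ be a weak solution, and let $h$ be Lipschitz with $\Delta h\in L^2$. If $\phi$ is a $u$-test spinor, so is $\nabla h\cdot\phi$, by (F2), and
\[
D(\nabla h\cdot\phi)=-(\Delta h)\phi-\nabla h\cdot D\phi-2\nabla_{\nabla h}\phi.
\]
Therefore
\begin{equation}\label{E:SCALAR0}
\int\<\psi,\phi\>\Delta h=-\int\<\psi,\nabla h\cdot D\phi+2\nabla_{\nabla h}\phi\>-\int\<\eta,\nabla h\cdot\phi\>.
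\end{equation}
If $h$ has compact support in $B$, take $\phi=\zeta_m\sigma$ near this support, with $\sigma$ constant, and let $m\to\infty$. Since $\Omega|\psi|\in L^1$, we obtain
\begin{equation}\label{E:SCALAR}
\int\psi\,\Delta h=\int\<J,\nabla h\>,\qquad|J|\leq C(\Omega|\psi|+|\eta|),
\end{equation}
where $J$ does not depend on $h$. For functions $F$ supported in $B$, put $\cI F(x)=\int F(y)d(x,y)^{1-n}\,dy$.

\begin{lem}\label{L:SPLIT}
Let $x\in B$, $r\leq8$ and $\xi\in L^q(B_r(x))$. Suppose that
\[
\int\xi\Delta h=\int\<J,\nabla h\>+\int h\,d\mu
\]
for all Lipschitz $h$ with bounded Laplacian and compact support in $B_r(x)$. Here $J\in L^1$ and the finite measure $\mu$ are supported in $B\cap B_r(x)$. Then $\xi=\xi_1+\xi_2$ on $B_{r/4}(x)$, where
\[
\sup|\xi_1|+r\operatorname{Lip}\xi_1\leq C\|\xi\|_{1,B_r(x)},\qquad|\xi_2|\leq C\cI|J|+C\int d(\cdot,y)^{2-n}d|\mu|(y).
\]
If $\xi$ is supported in $B_{r/4}(x)$, then $\xi_1=0$.
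\end{lem}

\begin{proof}
Let $\Gamma$ be the Green function of $B_{2r}(x)$. Let $\chi$ be a cutoff function as in (F3), supported in $B_r(x)$ and equal to $1$ on $B_{r/2}(x)$. Test with $h=\chi\int\Gamma_zF(z)\,dz$, for bounded $F$ supported in $B_{r/4}(x)$. This gives the decomposition, with $\xi_1(z)=\int\xi(2\<\nabla\chi,\nabla\Gamma_z\>+\Gamma_z\Delta\chi)$. This function is harmonic and bounded by $C\|\xi\|_{1,B_r(x)}$ on $B_{r/3}(x)$.
\end{proof}

The next lemma is a form of the Fefferman--Phong inequality \cite{Fe}.

\begin{lem}\label{L:FP}
For the Lebesgue norms on $B$,
\[
\|\cI(\Omega F)\|_q\leq\Psi\|F\|_q,\qquad\|\Omega\,\cI F\|_p\leq\Psi\|F\|_p,\qquad\|\cI F\|_q\leq C\|F\|_p.
\]
\end{lem}

\begin{proof}
The third inequality is that of Hardy, Littlewood and Sobolev, and the second is dual to the first. For the first, let $M_1F(x)=\sup_{r\leq4}r^{1-n}\int_{B_r(x)}|F|$. Splitting $F$ into its parts near and far from a given ball shows that the sharp maximal function of $\cI F$ is at most $CM_1F$. Also $\|\cI F\|_1\leq C\inf_BM_1F$. By the Fefferman--Stein inequality, $\|\cI F\|_q\leq C\|M_1F\|_q$. Finally, Lemma~\ref{L:OMEGA} gives $M_1(\Omega F)\leq\Psi(M|F|^{p_1'})^{1/p_1'}$, and $p_1'<q$.
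\end{proof}

\subsection{Decay of solutions}
The following estimate is the main step. To first order, $|\psi|$ behaves like $(\det G)^{1/8}$. We show that the errors are absorbed by the positivity in Bochner's inequality.

\begin{prop}\label{P:DECAY}
Let $\psi\in L^q(B)$ solve $D\psi=\eta$ weakly, with $|\eta|\leq1+|\psi|$. Then there are $C,\kappa>0$ such that $|\psi|\leq C(\det G)^\kappa$ almost everywhere on $B_1(x_0)$. In particular, $\psi$ is bounded there.
\end{prop}

\begin{proof}
Fix $x\in B_1(x_0)$. Let $r_j=\theta^j$ and $B^j=B_{r_j}(x)$, where $\theta$ is a small dimensional constant, chosen before $\eps$. We write $\|\cdot\|_{s,j}$ for $\|\cdot\|_{s,B^j}$. The constants $C_\theta$, $c_\theta$ and $\Psi$ may depend on $\theta$, while $C$ does not.

\smallskip
\noindent\textbf{Averages.} Let $\Gamma$ be the Green function of $B_2(x)$ with pole $x$. Let $F$ be smooth and concave, with $F(t)=t$ for $t\leq1$ and $F$ constant for $t\geq2$. Put $a_j=Cr_j^{2-n}$, with $C\geq1$ so large that $\{\Gamma\geq a_j\}\subset B_{r_j/2}(x)$, and let $\Gamma_j=a_jF(\Gamma/a_j)$. Then
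\[
\nu_j=-\Delta\Gamma_j=-a_j^{-1}F''(\Gamma/a_j)|\nabla\Gamma|^2
\]
is a probability measure on $B^j$ with density at most $Cr_j^{-n}$. The function $h_j=\Gamma_{j+1}-\Gamma_j$ has compact support in $B^j$, and
\[
\Delta h_j=\nu_j-\nu_{j+1},\qquad0\leq h_j\leq C_\theta r_j^{2-n},\qquad|\nabla h_j|\leq C_\theta r_j^{1-n}.
\]
For small $\theta$ we also have $h_j\geq r_j^{2-n}$ on $B^{j+1}$, since $\Gamma_{j+1}\geq3a_j$ there.

\smallskip
\noindent\textbf{The Gram matrix.} Put
\[
G_j=\int G\,d\nu_j,\quad T_j=L(G_j),\quad H_j=T_jGT_j^t-I,\quad\bar H_j=\int H_j\,d\nu_{j+1}.
\]
Then $\int H_j\,d\nu_j=0$ and, by \eqref{E:TRANS}, $T_j=(I+O(\Psi))T_{x,2r_j}$. By \eqref{E:BOCH2}, the matrix valued measure $\mathsf B=\Delta G-2KG$ dominates $2(\<\nabla^2u^i,\nabla^2u^l\>)$. In particular, it is positive semidefinite. Define $\mu_j\geq0$ by
\[
\mu_j^2=r_j^{2-n}\tr\big(T_j\mathsf B(B^j)T_j^t\big).
\]
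Testing against a cutoff function gives $\mu_j\leq\Psi$. The Sobolev--Poincar\'e inequality and Lemma~\ref{L:OMEGA} give
\begin{equation}\label{E:MU}
\|H_j\|_{2^*,j}+r_j\|\Omega\|_{p,j}\leq C\mu_j.
\end{equation}
We have $\bar H_j=-\int h_j\,d(\Delta H_j)$, and a positive semidefinite measure is controlled by its trace. Hence
\begin{equation}\label{E:HBAR}
|\bar H_j|\leq C_\theta(\mu_j^2+\eps r_j^2),\qquad\tr\bar H_j\leq-c_\theta\mu_{j+1}^2+C_\theta r_j^2.
\end{equation}
For the second inequality we used that $S_j=T_{j+1}T_j^{-1}=I+O(\Psi)$, which follows from the first.

Apply Lemma~\ref{L:SPLIT} to $H_j$ on $B^j$, with $\mu=\Delta H_j$. For the normalized norms on $B_{r_j/4}(x)$, the part $\xi_2$ satisfies $\|\xi_2\|_1\leq C(\mu_j^2+\eps r_j^2)$ and, by \eqref{E:MU}, $\|\xi_2\|_{2^*}\leq C\mu_j$. By interpolation, $\|\xi_2\|_q\leq\Psi(\mu_j+r_j)$. Therefore
\begin{equation}\label{E:HOSC}
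\|H_j-\bar H_j\|_{q,j+1}\leq C\theta\|H_j\|_{q,j}+\Psi(\mu_j+r_j).
\end{equation}
The same bound holds for $H_{j+1}=S_j(H_j-\bar H_j)S_j^t$.

\smallskip
\noindent\textbf{The spinor.} Put
\[
\sigma_j=\int\psi\,d\nu_j,\qquad E_j=\|\psi-\sigma_j\|_{q,j}+|\sigma_j|\,\|H_j\|_{q,j},\qquad R_j=r_j(1+|\sigma_j|+E_j).
\]
We compare $\psi$ on $B^j$ with $\phi_j=\sigma_j+\Lambda(H_j)\sigma_j$. We have $e_k(H_j)=L^{-1}P_k(L^{-1})^t$, where $L=L(I+H_j)$ and $|L^{-1}-I|\leq C|H_j|$. So, by \eqref{E:D},
\[
D\phi_j=\sum_kc_k\big(\Lambda(e_k(H_j)-P_k)-\Lambda(P_k)\Lambda(H_j)\big)\sigma_j,\qquad|D\phi_j|\leq C\Omega|H_j||\sigma_j|.
\]
The difference $\xi=\psi-\phi_j$ has $\int\xi\,d\nu_j=0$ and $\|\xi\|_{q,j}\leq CE_j$. It satisfies \eqref{E:SCALAR} on $B^j$, with
\[
|J|\leq C\Omega\big(|\psi-\sigma_j|+|H_j||\sigma_j|\big)+C(1+|\psi|).
\]
Let $\bar\xi=\int\xi\,d\nu_{j+1}=-\int\<J,\nabla h_j\>$. By \eqref{E:MU} and H\"older's inequality,
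\begin{equation}\label{E:SIGMA}
\sigma_{j+1}=\sigma_j+\Lambda(\bar H_j)\sigma_j+\bar\xi,\qquad|\bar\xi|\leq C_\theta(\mu_jE_j+R_j).
\end{equation}
Lemmas~\ref{L:SPLIT} and \ref{L:FP} give $\|\xi-\bar\xi\|_{q,j+1}\leq(C\theta+\Psi)E_j+C_\theta R_j$. Since $\psi-\sigma_{j+1}=\xi-\bar\xi+\Lambda(H_j-\bar H_j)\sigma_j$, we deduce from \eqref{E:HOSC} and \eqref{E:SIGMA} that
\begin{equation}\label{E:E}
E_{j+1}\leq(C\theta+\Psi)E_j+\Psi\mu_j|\sigma_j|+C_\theta R_j.
\end{equation}

\smallskip
\noindent\textbf{Iteration.} Fix $\theta\leq1/4$ so that $C\theta\leq1/8$ in \eqref{E:E}. From now on all constants may depend on $\theta$. Square \eqref{E:E} and \eqref{E:SIGMA}, and use \eqref{E:HBAR} together with $2\<\Lambda(\bar H_j)\sigma_j,\sigma_j\>=\frac14(\tr\bar H_j)|\sigma_j|^2$. With $c=c_\theta/4$ and $Q_j=r_j(1+|\sigma_j|^2+E_j^2)$, we obtain, for small $\eps$,
\begin{align*}
E_{j+1}^2&\leq\tfrac14E_j^2+\Psi\mu_j^2|\sigma_j|^2+CQ_j,\\
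|\sigma_{j+1}|^2&\leq\big(1-c\mu_{j+1}^2+\tfrac c4\mu_j^2\big)|\sigma_j|^2+C_1E_j^2+CQ_j.
\end{align*}
Hence $W_j=|\sigma_j|^2+4C_1E_j^2+r_j^{1/2}$ satisfies
\[
W_{j+1}\leq\big(1-c\mu_{j+1}^2+\tfrac c2\mu_j^2+Cr_j^{1/2}\big)W_j,
\]
and so $|\sigma_k|^2\leq CW_0\exp(-\frac c2\sum_{j\leq k}\mu_j^2)$. On the other hand, $\det G_{j+1}=\det G_j\det(I+\bar H_j)$, so \eqref{E:HBAR} gives
\[
\det G_k\geq C^{-1}\det G_0\,\exp\Big(-C\sum_{j\leq k}\mu_j^2\Big).
\]
Both $W_0$ and $1/\det G_0$ are bounded independently of $x$. Thus $|\sigma_k|\leq C(\det G_k)^\kappa$, with $C$ and $\kappa$ independent of $x$ and $k$. Now let $k\to\infty$ at a Lebesgue point of $\psi$ and $G$.
\end{proof}

\begin{lem}\label{L:DOM}
A spinor $\psi$ as in Proposition~\ref{P:DECAY} lies in $\cD_\loc(B_1(x_0))$.
\end{lem}

\begin{proof}
Let $a\in\cA_u$ be supported in $B_1(x_0)$, and take $\phi=a\sigma$ in \eqref{E:SCALAR0}. Since $\psi$ and $\eta$ are bounded, the right side is at most $C\|\nabla h\|_{L^2}$ in absolute value. Taking for $h$ the heat regularizations of $\<\psi,a\sigma\>$ shows that this function lies in $W^{1,2}$. Thus $a\psi$ is a test spinor. In particular, $\nabla\psi$ is defined, and $D\psi=\eta$, almost everywhere.

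Let $\chi\geq0$ be Lipschitz with compact support in $B_1(x_0)$, and put $h=\chi\,\zeta(|\psi|/\delta)$. By Proposition~\ref{P:DECAY}, $h\in\cA_u$. Apply \eqref{E:LICH} to $h\psi$ and cancel $|\nabla h|^2|\psi|^2$ from both sides:
\[
\int h^2|\nabla\psi|^2+h\<\nabla h,\nabla|\psi|^2\>\leq C\int\big(h|\nabla h||\psi|+h^2\big).
\]
The term containing $\zeta'$ on the left is non-negative, and $|\nabla h||\psi|\leq C(1+|\nabla\psi|)$. Hence $\int h^2|\nabla\psi|^2$ is bounded independently of $\delta$. As $\nabla\psi=0$ almost everywhere on $\{\psi=0\}$, we get $\chi\nabla\psi\in L^2$. By dominated convergence, $h\psi\to\chi\psi$ in the graph norm as $\delta\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:REG}}
Let $\phi$ be a $u$-test spinor supported in $B$. By \eqref{E:SCALAR} and Lemma~\ref{L:SPLIT}, $|\phi|\leq C\cI(\Omega|\phi|+|D\phi|)$. Lemma~\ref{L:FP} gives first $\|\Omega\phi\|_p\leq\Psi\|D\phi\|_p$, by absorption, and then
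\[
\|\phi\|_q\leq C\|D\phi\|_p.
\]
By the Hahn--Banach theorem, for every bounded $\eta$ on $B$ there is therefore a weak solution of $D\xi=\eta$ with $\|\xi\|_q\leq C\|\eta\|_p$. By Lemma~\ref{L:DOM}, $\chi\xi\in\cD$ for any cutoff function $\chi$ supported in $B_1(x_0)$. Thus
\[
\Big|\int\<\chi\psi,\eta\>\Big|=\Big|\int\<\psi,D(\chi\xi)-\nabla\chi\cdot\xi\>\Big|\leq C\|\psi\|_2\|\xi\|_2\leq C\|\psi\|_2\|\eta\|_p.
\]
Hence $\psi\in L^q$ near $x_0$. Lemma~\ref{L:DOM}, applied to $\psi$ on a smaller ball, completes the proof.\hfill$\square$

\section{Proof of Theorem~\ref{T:DIRAC}}\label{S:DIRAC}

Only self-adjointness remains to be proved. Since $\cD\subset L^2$ is compact, $D^*D$ has an orthonormal basis of eigenspinors. Let $D^*D\phi=\lambda^2\phi$, with $\lambda$ of either sign, and put
\[
\psi=D\phi+\lambda\phi,\qquad\text{so that}\qquad D^*\psi=\lambda\psi.
\]
It suffices to prove that $\psi\in\cD$. Indeed, each $\phi$ is then a sum of eigenspinors of $D$, and a closed symmetric operator whose eigenvectors span a dense subspace is self-adjoint.

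Let $U$ be the largest open set with $\psi\in\cD_\loc(U)$, and suppose that $Z=X\setminus U$ is non-empty. By Proposition~\ref{P:REG}, $Z\cap\cR=\emptyset$. Let $\rho=d(\cdot,Z)$. On $U$ we use the upper semicontinuous representative of $|\psi|$. Lemma~\ref{L:SUB} and the mean value inequality show that $\rho|\psi|$ is bounded. For $y\in Z$, put
\[
N(y,r)=\sup_{B_r(y)\setminus Z}\rho|\psi|.
\]
We will show that $N$ decays fast enough for $Z$ to be removable.

\subsection{Cones of codimension two}
Let $Y_\beta$ be the product of $\R^{n-2}$ and a flat cone, with metric $dz^2+ds^2+\beta^2s^2d\varphi^2$, where $\varphi\in\R/2\pi\Z$ and $0<\beta\leq1-\eps_0$. The map $u=(z,s^{1/\beta}e^{i\varphi})$ is a harmonic homeomorphism onto $\R^{n-2}\times\mathbb C$. The first lemma says that the spin structure of $X$ induces the bounding spin structure around the axis $\{s=0\}$.

\begin{lem}\label{L:BOUND}
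Suppose that $Y_\beta$ is a blow-up, and let $u_i$ be harmonic maps converging to $u$ on the balls of radius $3$ about a point of the axis. Let $Q=B^{n-2}\times B^2$ be the product of the open unit balls, and let $A=B^{n-2}\times(B^2\setminus\bar B^2_\tau)$, where $0<\tau<1$. For large $i$, after reflecting the first coordinate if necessary, $u_i$ can be made a spin chart on $u_i^{-1}(A)$.
\end{lem}

\begin{proof}
For large $i$, the map $u_i:u_i^{-1}(Q)\to Q$ is proper. By Lemma~\ref{L:LIMIT} it is a chart, hence a homeomorphism, over $A$. We may assume that it preserves orientation there. The spin structures coming from $X$ and from $\R^n$ differ by a class $\kappa\in H^1(A;\Z_2)\cong\Z_2$.

Glue $u_i^{-1}(Q)$ to $B^{n-2}\times(S^2\setminus\bar B^2_\tau)$ along $A$. This gives an oriented manifold $W$ and a proper map $F:W\to B^{n-2}\times S^2$ of degree one. The class $w_2(W)$ is the Mayer--Vietoris coboundary of $\kappa$. Let $b$ generate $H_c^{n-2}(B^{n-2}\times S^2;\Z_2)$. If $\kappa\neq0$, then $w_2(W)$ is the pullback of the generator of $H^2(S^2;\Z_2)$, and so $w_2(W)\cup F^*b\neq0$. But Wu's formula gives $w_2(W)\cup F^*b=\mathrm{Sq}^2F^*b=F^*\mathrm{Sq}^2b=0$. Hence $\kappa=0$.
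\end{proof}

\begin{lem}\label{L:CONE}
Let $\alpha=\eps_0/4$. Let $\xi$ be a harmonic spinor on $B_{1/2}(0)\cap\{s>0\}\subset Y_\beta$ whose components in the frame of $u$ are single valued. If $|\xi|\leq1/s$, then $|\xi|\leq C(n)s^\alpha$ on $B_{1/4}(0)$.
\end{lem}

\begin{proof}
The polar frame makes one full turn relative to the frame of $u$. So in the polar frame $\xi$ is a sum of Fourier modes $e^{im\varphi}$ with $m\in\Z+\frac12$, and
\[
D=D_z+c_s\Big(\partial_s+\frac1{2s}\Big)+\frac{c_\varphi}{\beta s}\partial_\varphi.
\]
We estimate $v(z,s)=(\frac1{2\pi}\int|\xi|^2d\varphi)^{1/2}\leq1/s$. As the constants below depend only on $n$, we may first mollify $\xi$ in $z$ and keep only finitely many modes. Then $D_z\xi=O(1/s)$.

Split each mode into eigenvectors of $ic_sc_\varphi$. Each part $w$ is $O(1/s)$ and satisfies
\[
\partial_sw=\gamma w/s+O(1/s),\qquad\gamma=-\tfrac12\pm m/\beta.
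\]
Here $\gamma\geq2\alpha$ or $\gamma\leq-1-2\alpha$. Integrate $\partial_s(s^{-\gamma}w)$ from a fixed radius in the first case, and from $0$ in the second. In both cases $w=O(1)$. Thus $v$ is locally bounded.

The covariant derivative in the unit angular direction acts on these parts by $i(m/\beta\pm\frac12)/s$, which has modulus at least $2\alpha/s$. Since $\nabla^*\nabla\xi=0$, it follows that $\Delta v\geq4\alpha^2v/s^2$, where $v$ is regarded as a rotationally symmetric function on $\R^n$. Being bounded, $v$ is subharmonic across the axis. So $v\leq C(n)$ on $B_{0.45}(0)$, by the mean value inequality.

For $|z_0|\leq0.4$, the function $b=s^\alpha+\alpha^2|z-z_0|^2/n$ satisfies $\Delta b\leq4\alpha^2b/s^2$. The maximum principle on the ball of radius $0.05$ about $(z_0,0)$ gives $v\leq C(n)b$, and hence $v(z_0,s)\leq C(n)s^\alpha$. The pointwise bound now follows from the mean value inequality on balls of radius $s/2$.
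\end{proof}

\subsection{Blowing up}
We call a pair $(y,r)$, with $y\in Z$, \emph{$\delta$-conical} if $r\leq\delta$ and the following holds. For all $y'\in Z\cap B_r(y)$ and $r'\leq r$, the space $(X,d/r',y')$ is within $\delta$, in the pointed Gromov--Hausdorff distance, of a metric cone based at a vertex.

Such pairs exist for every $\delta>0$. Indeed, by (F1), $Z$ is the union of the closed sets $Z_m$ of points at which the distance to a cone is at most $\delta$ for all $r'\leq1/m$. By Baire's theorem, some $Z_m$ has interior points in $Z$.

Put $\alpha_{n-2}=\alpha$ and $\alpha_k=0$ for $k\leq n-3$.

\begin{lem}\label{L:BLOW}
There is a constant $C_0$ with the following property. For every $\tau>0$ there is $\delta>0$ such that, if $(y,r)$ is $\delta$-conical, then for some $k\leq n-2$:
\begin{itemize}
\item[(1)] for each $t\in[\tau,1]$, the set $Z\cap B_{r/16}(y)$ is covered by at most $C_0t^{-k}$ balls of radius $tr$ centered in it;
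\item[(2)] $|\psi|\leq C_0(\rho/r)^{\alpha_k}N(y,r)/r$ on $B_{r/8}(y)\cap\{\rho\geq\tau r\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $(y_i,r_i)$ be $\delta_i$-conical, with $\delta_i\to0$. It suffices to show that (1) and (2) hold along a subsequence, with a constant $C_0$ depending only on $X$.

Rescale so that $r_i=1$ and pass to a blow-up $Y=\R^k\times C(\Sigma)$, with $k$ maximal. We have $k\neq n$ because $y_i\notin\cR$, and $k\neq n-1$ by (F1). The sets $Z\cap B_1(y_i)$ subconverge to a set $Z_\infty$ of cone vertices of $Y$. By the splitting theorem, all vertices lie on the axis $\R^k\times\{o\}$. This proves (1).

For (2), we may assume that $N(y_i,r_i)>0$. Let $\psi_i$ be the multiple of $\psi$ for which $\sup_{B_1(y_i)}\rho|\psi_i|=1$ in the rescaled metric. By Lemma~\ref{L:SUB} and (F4), $|\psi_i|$ subconverges in $L^2_\loc(B_{1/2}\setminus Z_\infty)$ to a function $v$ such that $v^{1-1/n}$ is subharmonic. Moreover, $v\leq1/s$, where $s$ is the distance to the axis. We claim that
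\begin{equation}\label{E:V}
v\leq Cs^{\alpha_k}\quad\text{on }B_{1/4}.
\end{equation}

Suppose that $k\leq n-3$. Then $s^{2-n+k}$ is harmonic off the axis and blows up faster than $v^{1-1/n}$. So, for every $t>0$, the function $(v^{1-1/n}-ts^{2-n+k})_+$ vanishes near the axis and is subharmonic on $B_{1/2}$. It is dominated by the integrable function $1/s$, so it is bounded on $B_{1/4}$ independently of $t$. This gives \eqref{E:V}.

Suppose that $k=n-2$. Then $Y=Y_\beta$, and $\beta\leq1-\eps_0$ because $y_i\notin\cR$. By Lemmas~\ref{L:BOUND}, \ref{L:SUB} and \ref{L:LIMIT}, the $\psi_i$ subconverge off the axis to a spinor as in Lemma~\ref{L:CONE}. This gives \eqref{E:V} again.

Finally, $s\leq d(\cdot,Z_\infty)$. So (2) follows for large $i$ from \eqref{E:V} and the mean value inequality on the balls $B_{\rho(x)/2}(x)$.
\end{proof}

\subsection{Removing the singular set}
Let $0<\theta<1/16$, put $\tau=\theta^2$, and let $\delta$ be given by Lemma~\ref{L:BLOW}. Let $(y,r)$ be $\delta$-conical, with associated integer $k$. We claim that
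\begin{equation}\label{E:IMPROVE}
\rho|\psi|\leq2C_0\theta^{1+\alpha_k}N(y,r)\quad\text{on }B_{r/8}(y)\cap\{0<\rho\leq\theta r\}.
\end{equation}
At a point $x$ with $\rho(x)\geq\tau r$, this follows from part (2) of the lemma. Otherwise, let $y'$ be a point of $Z$ nearest to $x$, and let $r'=\rho(x)/2\tau$. Then $B_{r'}(y')\subset B_r(y)$, so $(y',r')$ is $\delta$-conical. Part (2) for this pair gives $\rho|\psi|(x)\leq2C_0\tau N(y,r)$, which proves \eqref{E:IMPROVE}.

By part (1), we can cover $Z\cap B_{r/16}(y)$ by at most $C\theta^{-k}$ balls $B_{\theta r/16}(y')$ centered in it. The pairs $(y',\theta r)$ are $\delta$-conical, and \eqref{E:IMPROVE} gives
\[
\sum_{y'}(\theta r)^{n-4}N(y',\theta r)^2\leq C\theta^{\,n-2-k+2\alpha_k}\,r^{n-4}N(y,r)^2.
\]
The exponent of $\theta$ is at least $2\alpha$, and $C$ does not depend on $\theta$. Fix $\theta$ so that $C\theta^{2\alpha}\leq1/2$, and fix a $\delta$-conical pair $(y_0,r_0)$. By induction, for $r_j=\theta^jr_0$, the set $Z\cap B_{r_0/16}(y_0)$ is covered by balls $B_{r_j/16}(y')$ with
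\[
\sum_{y'}r_j^{n-4}N(y',r_j)^2\leq C2^{-j}.
\]

Let $\chi$ be a cutoff function supported in $B_{r_0/32}(y_0)$ and equal to $1$ near $y_0$, and let $h_j=\zeta(4\rho/r_j)$. Then $h_j\chi\psi\in\cD$. For $j\geq1$, the support of $\chi\nabla h_j$ lies in $\{\rho\geq r_j/4\}$ and in the union of the balls $B_{r_j}(y')$. Therefore
\[
\int\chi^2|\nabla h_j|^2|\psi|^2\leq C\sum_{y'}r_j^{n-4}N(y',r_j)^2\longrightarrow0.
\]
It follows that $h_j\chi\psi\to\chi\psi$ and that $D(h_j\chi\psi)$ converges in $L^2$. Hence $\chi\psi\in\cD$ and $y_0\in U$, a contradiction.\hfill$\square$

\section{Proof of Theorem~\ref{T:KO}}\label{S:KO}

The product of $X$ with a round sphere $S^m$ is again a spin $\RCD$ manifold. If it is $KO$-orientable, so is $X$, as one sees by pushing forward to $\widetilde{KO}_{n+m}(X_+\wedge S^m)=KO_n(X)$. We may therefore assume that $8$ divides $n$. Then $\bS$ is $\Z_2$-graded and $D$ is odd.

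By Theorem~\ref{T:DIRAC}, $D$ is an unbounded real Fredholm module over $C(X)$. Since $X$ is a compact ANR, it defines a class $[D]\in KO_0(X)\cong KO_n(X)$ (see \cite{BJ,Ks}). Let $\pi:X\to S^n$ have degree one, and let $b$ generate $\widetilde{KO}{}^0(S^n)$. We must show that $\<\pi^*b,[D]\>=\pm1$. We do this by Witten's method of localization \cite{Wi}.

Choose a spin chart $u$. In it, choose a point $x$ with tangent cone $\R^n$ that is a Lebesgue point of $G$ and of $|\nabla^2u|^2$, with $\det G(x)>0$. After an affine change, $u(x)=0$ and $G(x)=I$. As $r\to0$, the maps $u/r$ on $(X,d/r,x)$ converge to an isometry onto $\R^n$. Their Gram matrices tend to $I$, and their Hessians tend to $0$, in $L^2_\loc$. In particular, $|u(y)|/d(x,y)\to1$ as $y\to x$.

Take $\pi$ to be $u$ followed by a smooth map collapsing the complement of a small ball. By \cite{ABS}, $\pi^*b$ is represented by a graded bundle $E$ with an odd symmetric endomorphism $\Phi$ that is invertible away from $x$. Near $x$, $E$ is trivial with fiber $\bS$, and $\Phi=\hat c(u)$. Here $\hat c(z)$ is Clifford multiplication composed with the grading, so that $\hat c(z)^2=|z|^2$. Both $\Phi$ and the projection defining $E$ are Lipschitz, and we take the latter constant near $x$.

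The pairing $\<\pi^*b,[D]\>$ is the index of the twisted operator $D_E$ on the graded tensor product. It is therefore also the index of the self-adjoint operator $B_t=D_E+t\Phi$. The anticommutator of $D_E$ and $\Phi$ is bounded, so \eqref{E:LICH} gives, for $t\geq1$,
\begin{equation}\label{E:WITTEN}
\|B_t\phi\|^2\geq c\|\nabla\phi\|^2+ct^2\|d(x,\cdot)\phi\|^2-Ct\|\phi\|^2.
\end{equation}

Rescale by $r=t^{-1/2}$. The model for $t^{-1/2}B_t$ is the operator $B_\infty=D+\hat c(z)$ on $\R^n$. Its square is the supersymmetric harmonic oscillator, whose $L^2$ kernel is one-dimensional.

Let $g$ be a smooth, compactly supported section on $\R^n$. Let $a$ be a smooth function on matrices, equal to $1$ near $I$ and with compact support in the positive definite ones. Then $\phi_t=a(G)g(u/r)$ has test spinors as its components, and
\[
t^{-1}\|B_t\phi_t\|^2/\|\phi_t\|^2\longrightarrow\|B_\infty g\|^2/\|g\|^2.
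\]
Letting $g$ approach the kernel of $B_\infty$, we see that the lowest eigenvalue of $B_t^2$ is $o(t)$.

Conversely, suppose that $t_i\to\infty$, $\|\phi_i\|=1$ and $\|B_{t_i}\phi_i\|^2=o(t_i)$. By \eqref{E:WITTEN}, the rescaled and normalized spinors have bounded energy and bounded second moments. By Lemma~\ref{L:LIMIT}, they subconverge strongly in $L^2$ to a unit vector in $\ker B_\infty$. Two such sequences cannot be orthogonal. So, for large $t$, the second eigenvalue of $B_t^2$, counted with multiplicity, is at least $c't$ for some $c'>0$.

The lowest eigenvalue of $B_t^2$ is thus simple for large $t$. Since $B_t$ is odd and self-adjoint, the non-zero eigenvalues of $B_t^2$ have even multiplicity. Hence $\ker B_t$ is one-dimensional, and the index is $\pm1$.\hfill$\square$

\section{Proof of Theorem~\ref{T:PL}}\label{S:PL}

We use three classical facts.
\begin{itemize}
\item The element $\mu$ of the stable stem $\pi_9^s$ has non-zero Hurewicz image in $KO_9(\mathrm{pt})\cong\Z_2$ (Adams \cite{Ad}).
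\item For every $k\geq3$, it is represented by an element $\mu_k\in\pi_{k+9}(S^k)$ (Toda \cite{To}).
\item For $m\geq3$, the obstruction to realizing an $S^{m-1}$-fibration over $S^{10}$ by a piecewise-linear block bundle lies in $\pi_9(G_m/\widetilde{PL}_m)\cong\pi_9(G/PL)=0$ (Rourke and Sanderson \cite{RS}; see \cite{MM} for $G/PL$).
\end{itemize}

Let $k=n-10\geq3$. Regard $\mu_k$ as an element of $\pi_9$ of the space of based degree one self-maps of $S^k$. It is the clutching function of an $S^k$-fibration over $S^{10}$ with a section. Let $M$ be the total space of a piecewise-linear sphere block bundle realizing this fibration. Then $M$ is a closed, $2$-connected piecewise-linear $n$-manifold.

Collapsing the section gives a map from $M$ to the Thom space $T=S^k\cup_{\pm\mu_k}e^n$, and the composite $M\to T\to S^n$ has degree one for a suitable orientation. In the exact sequence
\[
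\widetilde{KO}_n(T)\longrightarrow\widetilde{KO}_n(S^n)\longrightarrow\widetilde{KO}_{n-1}(S^k)\cong KO_9(\mathrm{pt}),
\]
the second map sends a generator to the Hurewicz image of $\mu$, which is non-zero. So the first map is not surjective, and $M$ is not $KO$-orientable.

A closed manifold homotopy equivalent to $M$ is $2$-connected, hence spin, and it is not $KO$-orientable. By Theorem~\ref{T:KO}, no metric makes it an $\RCD(K,n)$ manifold. In particular, it has no Alexandrov metric.\hfill$\square$

\end{document}
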